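\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\title[Positive Ricci curvature and mean-convex boundary]{Spaces of metrics with positive Ricci curvature and mean-convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

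\begin{document}

\begin{abstract}
We prove that on a compact orientable three-manifold with boundary the space of metrics with positive Ricci curvature and mean-convex boundary is either empty or contractible. The same holds for nonnegative Ricci curvature, for positive or nonnegative sectional curvature, and for metrics without closed minimal surfaces. The proof compares the level set flow with barrier functions, which, unlike flows with surgery, can be chosen continuously in families.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Most of what is known about spaces of positively curved metrics in dimension three comes from geometric flows. On closed manifolds, Hamilton \cite{Ham} showed that the Ricci flow deforms every metric of positive Ricci curvature to a round one. For positive scalar curvature, Marques \cite{Mar} proved that the moduli space is connected, and Bamler-Kleiner \cite{BK} proved that the space of metrics is empty or contractible. Carlotto-Li \cite{CL} extended the latter theorem to manifolds with mean-convex boundary. For nonnegative Ricci curvature, Ach\'e-Maximo-Wu \cite{AMW} treated the three-ball with strictly \emph{convex} boundary. They showed that the space of such metrics is connected and that its moduli space is contractible.\\

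The corresponding problem for Ricci curvature and \emph{mean-convex} boundary has remained open. In this case the manifold can be a handlebody of any genus \cite{MSY,LM,FL}, and to our knowledge not even connectedness was known in positive genus. The arguments in \cite{AMW,CL} pass to the double and run the Ricci flow. But the double of a handlebody of positive genus has no metric of positive Ricci curvature. Mean curvature flow with surgery is the natural alternative. It has produced mean-convex foliations \cite{HK}, and has been used to count the components of spaces of mean-convex spheres and tori \cite{BHH1,BHH2,BM}. However, surgeries do not depend continuously on the data, so these arguments do not reach higher homotopy groups. In this paper, we determine the full homotopy type in every genus. Throughout, $X$ is a compact connected orientable three-manifold with nonempty boundary, mean-convex means $H>0$, and spaces of metrics carry the smooth topology.

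\begin{theorem}\label{thm_main}
The space of metrics on $X$ with positive Ricci curvature and mean-convex boundary is contractible if $X$ is a handlebody, and is empty otherwise. The same is true for nonnegative Ricci curvature, for positive sectional curvature, and for nonnegative sectional curvature.
\end{theorem}

We call a metric with mean-convex boundary \emph{horizon-free} if it admits no closed embedded minimal surface. This is automatic if $\Ric\geq0$. Theorem \ref{thm_main} is a special case of the following result:

\begin{theorem}\label{thm_general}
The space of horizon-free metrics on $X$ is contractible if $X$ is a handlebody, and is empty otherwise. The same is true for each of the six subspaces where the sectional, Ricci or scalar curvature is positive, or is nonnegative.
\end{theorem}

We can also treat minimal boundary. Such metrics arise by cutting a closed manifold of positive Ricci curvature along a two-sided minimal surface.

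\begin{corollary}\label{cor_minimal}
If $X$ is a handlebody, then the space of metrics with $\Ric>0$ and $H\geq 0$, and the space of metrics with $\Ric>0$ and $H=0$, are weakly contractible.
\end{corollary}

\begin{remark}
Our proof uses the theorem of Carlotto-Li \cite{CL} and Hatcher's proof of the Smale conjecture \cite{Hat}, and does not reprove either of them.
\end{remark}

One step of our proof has a parallel in Haslhofer's construction of flows with surgery \cite{Has1,Has2}. There, the smooth evolution is not controlled by a priori estimates. It is instead compared with the level set flow, from which it inherits its structure and its long-time behaviour. We make a similar comparison for a softer smooth object, namely a nonnegative function whose Hessian has positive trace on all two-planes wherever the function is positive. Such barriers form a convex cone, so they can be patched together in families. We show that the complement of every time slice of the level set flow is swept out by a barrier. By White's theorem on the long-time behaviour \cite{Whi}, all closed minimal surfaces of a metric with positive scalar curvature are then trapped in finitely many balls, and these traps persist when the metric is perturbed.

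Next, we remove the horizons from any family of metrics with positive scalar curvature, by conformal changes inside nested traps. This destroys the curvature condition. To restore it, we shrink $X$ through mean-convex domains into an arbitrarily small neighborhood of a graph, continuously in families. Along this graph, positive sectional curvature can be created by a conformal change that is small in $C^1$. Together, the two deformations reduce Theorem \ref{thm_general} to the theorem of Carlotto-Li.

Several ingredients have precedents. The cores in Section \ref{sec_def} are modelled on those of Harvey-Lawson \cite{HL} and Slodkowski-Tomassini \cite{ST}. For mean-convex functions on manifolds without minimal hypersurfaces see Gromov \cite{Gro}, and for lowering curvature by a conformal change with a convex function see Lytchak-Stadler \cite{LS}. Keeping thin tubes in place of surgery necks is the idea of Buzano-Haslhofer-Hershkovits \cite{BHH1}, and our logarithmic barrier is a version of the handles of Lawson-Michelsohn \cite{LM}. The boundary deformation in the proof of Corollary \ref{cor_minimal} is in the spirit of B\"ar-Hanke \cite{BH}.

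\bigskip

\section{Definitions and basic properties}\label{sec_def}

In this section, we introduce barriers and their cores. We write $\nu$ for the outward unit normal, with the sign of $H$ chosen so that Euclidean balls are mean-convex. Level sets of a function are cooriented by its gradient. A \emph{family} of metrics, functions or maps always depends continuously on the parameter in the smooth topology.

\begin{definition}[two-convex functions]
For a $C^2$-function $f$ we set
\begin{equation}
\Delta_2f(x):=\min_{P}\, \tr_P\nabla^2f,
\end{equation}
where $P$ ranges over the two-planes in $T_xX$. This is the sum of the two smallest eigenvalues of the Hessian. We say that $f$ is \emph{two-convex} at $x$ if $\Delta_2f(x)>0$.
\end{definition}

\begin{definition}[curvature conditions]
For a function $S$ on the two-planes in $T_xX$ and $j\in\{1,2,3\}$ we set
\begin{equation}
\kappa_j(S):=\min\, \big(S(e_1^\perp)+\ldots+S(e_j^\perp)\big),
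\end{equation}
where the minimum is over all orthonormal bases $e_1,e_2,e_3$. We denote by $\HH$ the space of horizon-free metrics on $X$. We denote by $\HH_j^{>}$ and $\HH_j^{\geq}$ the subspaces where $\kappa_j(\sec)>0$ and $\kappa_j(\sec)\geq0$, respectively.
\end{definition}

Note that $\kappa_j$ is concave and monotone in $S$, and that $j=1,2,3$ correspond to sectional, Ricci and scalar curvature. If $\tilde g=e^{2\varphi}g$, and $n$ is a $g$-unit normal of the plane $P$, then
\begin{align}
e^{2\varphi}\,\widetilde{\sec}(P)&=\sec(P)-\tr_P\nabla^2\varphi-d\varphi(n)^2,\label{conf_sec}\\
e^{2\varphi}\,\widetilde{\tr}_P\tilde\nabla^2f&=\tr_P\nabla^2f+2\,d\varphi(n)\,df(n),\label{conf_hess}\\
e^{\varphi}\tilde\lambda_i&=\lambda_i+\partial_\nu\varphi,\label{conf_A}
\end{align}
where $\lambda_1,\lambda_2$ are the principal curvatures of a surface with unit normal $\nu$.

\begin{convention}
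We fix a smooth function $\theta:\R\to[0,\infty)$ that vanishes on $(-\infty,0]$ and satisfies $\theta',\theta''>0$ on $(0,\infty)$.
\end{convention}

\begin{proposition}[basic properties]\label{prop_basic}
The following hold.
\begin{enumerate}[(a)]
\item We have $\Delta_2(f+h)\geq\Delta_2f+\Delta_2h$ and $\Delta_2\theta(f)\geq\theta'(f)\Delta_2f$.
\item Regular level sets of two-convex functions are mean-convex. Conversely, if at each point of a compact set $df\neq0$ and the level set of $f$ is mean-convex, then $e^{pf}$ is two-convex on this set for large $p$.
\item The restriction of $f$ to a minimal surface has no local maximum at a point where $f$ is two-convex.
\item If $f$ is two-convex at $x$ for $g$, and $\chi'\geq0$, then $f$ is two-convex at $x$ for $e^{2\chi(f)}g$.
\item Given a compact family of metrics with mean-convex boundary, there is a smooth function $b:X\to[0,1]$ with $\{b=1\}=\partial X$ that is two-convex and without critical points on $\{b>0\}$ for all of them. Given also a compact family of vector fields $Z$ pointing strictly outwards along $\partial X$, we can arrange that $Zb>0$ on $\{b>0\}$.
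\end{enumerate}
\end{proposition}

\begin{proof}
Item (a) is clear. Item (b) follows from the formula
$\tr_P\nabla^2e^{pf}=pe^{pf}(\tr_P\nabla^2f+p|df|_P|^2)$
and compactness. On a minimal surface $\Sigma$ we have $\Delta_\Sigma f=\tr_{T\Sigma}\nabla^2f$, which gives (c), and \eqref{conf_hess} gives (d). For (e), take a function $\rho$ with $\rho<0$ in $\Int X$, and $\rho=0$, $\partial_\nu\rho>0$ on $\partial X$. By (b) we can assume that $\rho$ is two-convex with $Z\rho>0$ on a thin collar $\{\rho\geq-\eta\}$. Set $b=\theta(\rho+\eta)/\theta(\eta)$.
\end{proof}

We will use barriers in two versions, with and without a vector field.

\begin{definition}[barriers and cores]
Fix a metric $g$, a compact and possibly empty set $B\subset X$, and optionally a smooth vector field $Z$. We call $f$ \emph{good} at $x$ if it is two-convex at $x$ and, in case $Z$ is given, $Zf(x)>0$. A \emph{barrier} is a smooth function $v:X\to[0,\infty)$ that vanishes on $B$ and is good on $\{v>0\}$. The \emph{core} $C$ is the common zero set of all barriers.
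\end{definition}

By continuity, a barrier satisfies $\Delta_2v\geq0$, and $Zv\geq0$ if $Z$ is given, on all of $X$. Hence, barriers form a convex cone.

\begin{lemma}[cores]\label{lemma_core}
There is a barrier whose zero set equals $C$. Moreover, if $x\in C\setminus B$, and $f$ is a $C^2$-function near $x$ that is good at $x$, then $f|_C$ does not have a local maximum at $x$.
\end{lemma}

\begin{proof}
Cover $X\setminus C$ by countably many sets $\{v_i>0\}$, where the $v_i$ are barriers. If $\eps_i>0$ decays fast enough, then $v=\sum\eps_iv_i$ is a barrier with zero set $C$.

Suppose that $f|_C$ has a local maximum at $x$. Replace $f$ by its second order Taylor polynomial minus a small positive definite quadratic form, and subtract a constant. We can then assume that $f$ is smooth and good on the closure of a neighborhood $U$ of $x$ that is disjoint from $B$, that $f(x)=0$, and that $f<0$ on $C\cap\bar U\setminus\{x\}$. Let $\zeta\geq0$ be a cutoff function supported in $U$ that equals $1$ on a smaller open neighborhood $U'$ of $x$. For small $\eta>0$ we have $f+\eta<0$ on $C\cap\bar U\setminus U'$. Thus, for $h=\zeta\,\theta(f+\eta)$, the set $\mathrm{spt}(h)\setminus U'$ is a compact subset of $\{v>0\}$. In $U'$ the function $h$ is good wherever it is positive. It follows that $Mv+h$ is a barrier for large $M$. It is positive at $x$, which contradicts $x\in C$.
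\end{proof}

\bigskip

\section{Comparison with the level set flow}

In this section, we identify the cores of the barriers without vector field, and use this to trap horizons. Let $g$ be a metric on $X$ with mean-convex boundary, and extend $(X,g)$ to a closed Riemannian manifold. A \emph{weak set flow} is a closed subset of space-time with the property that every smooth mean curvature flow of closed embedded surfaces that is disjoint from it at some time stays disjoint from it. The \emph{level set flow} $\{K_t\}_{t\geq0}$ is the largest weak set flow with $K_0=X$, see \cite{Ilm,Whi}. We need the following theorem.

\begin{theorem}[{White \cite[Sections 3 and 11]{Whi}}]\label{thm_white}
We have $K_{t'}\subset\Int K_t$ for $t'>t$. Either $K_t$ is empty for large $t$, or $K_t$ is a smooth domain for large $t$, whose boundary moves by mean curvature and converges smoothly, with one or two sheets, to a finite union of closed embedded stable minimal surfaces.
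\end{theorem}

In the second case $\partial K_t$ is mean-convex for large $t$, by the strong maximum principle. The next result plays the role of the comparison between flows with surgery and the level set flow in \cite[Section 3]{Has2}.

\begin{proposition}[comparison with the level set flow]\label{prop_comp}
For every $T>0$ there is a smooth function $v\geq0$ on $X$ with $\{v=0\}=K_T$ that is two-convex on $\{v>0\}$. Moreover, every component of $X\setminus K_T$ meets $\partial X$.
\end{proposition}

\begin{proof}
Suppose that $A\subseteq X$ is compact and has the following property:
\begin{itemize}
\item[$(\ast)$] If $\{M_t\}_{t\in[t_0,t_1]}$, where $[t_0,t_1]\subseteq[0,T]$, is a smooth flow that avoids $K_t$ for all $t$, and $M_{t_0}\cap A=\emptyset$, then $M_t\cap A=\emptyset$ for all $t$.
\end{itemize}
Then adding $A$ to $K_t$ for $t\leq T$ gives a weak set flow, so $A\subseteq K_T$ by maximality. If $W$ were a component of $X\setminus K_T$ not meeting $\partial X$, then $\bar W$ would satisfy $(\ast)$, because $\partial W\subset K_t$ for $t\leq T$. This proves the second assertion.

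Now let $C$ be the core for $B=K_T$. By Lemma \ref{lemma_core} (cores), it suffices to check that $C$ satisfies $(\ast)$. Given $M_t$, set $\rho(x,t)=\dist(x,M_t)$. There are constants $L,\rho_0>0$ such that on $\{0<\rho<\rho_0\}$ the function $\rho$ is smooth and
\begin{equation}
|\partial_t\rho-\Delta\rho|\leq L\rho.
\end{equation}
Decreasing $\rho_0$, we can assume that $\rho>\rho_0$ on $K_T\times[t_0,t_1]$ and on $C\times\{t_0\}$. If $M_t$ ever meets $C$, then there is a first time $t>t_0$ at which $\min_Ce^{2Lt}\rho=\rho_0/2$. Let $x\in C\setminus K_T$ be a point where this minimum is attained. At $(x,t)$ we have $\partial_t\rho\leq-2L\rho$, and hence $\Delta\rho<0$. So the level set of $-\rho$ is mean-convex at $x$, and $e^{-p\rho}$ is two-convex at $x$ for large $p$. Its restriction to $C$ has a maximum at $x$, which contradicts Lemma \ref{lemma_core} (cores).
\end{proof}

\begin{corollary}[horizon-free metrics]\label{cor_hf}
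A metric with mean-convex boundary is horizon-free if and only if it admits a two-convex function $u:X\to\R$. In this case we can arrange that $u<0$ in $\Int X$, and $u=0$, $\partial_\nu u>0$ on $\partial X$, and we can choose $u$ continuously in compact families. The space $\HH$ is open, contains all metrics with $\Ric\geq0$ and mean-convex boundary, and is nonempty if and only if $X$ is a handlebody.
\end{corollary}

\begin{proof}
A two-convex function excludes closed minimal surfaces by Proposition \ref{prop_basic}(c). Conversely, if $g$ is horizon-free, then $K_T=\emptyset$ for some $T$, and Proposition \ref{prop_comp} (comparison with the level set flow) gives a two-convex function $v$. Take $b$ from Proposition \ref{prop_basic}(e), and a cutoff function $\zeta$ that equals $1$ on $\{b\leq1/2\}$ and vanishes near $\partial X$. For small $\eps>0$ the function $u=b-1+\eps\zeta v$ is two-convex and has the desired boundary behaviour. It is negative in $\Int X$, since it has no interior maximum. The conditions on $u$ are convex in $u$ and open in $g$. So $\HH$ is open, and $u$ can be chosen in families by a partition of unity.

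A Morse perturbation of $u$ has only critical points of index $0$ and $1$, so $X$ is a handlebody. If $\Ric\geq0$, then there is no closed minimal surface, by the second variation formula along a shortest geodesic from it to $\partial X$, cf.\ \cite{FL}. Finally, every handlebody embeds in $\R^3$ as a mean-convex domain \cite{LM}.
\end{proof}

From now on, we assume that $X$ is a handlebody. In particular, $\partial X$ is connected, every closed embedded surface in $\Int X$ is two-sided, and every embedded sphere bounds a ball.

\begin{definition}[traps]
A \emph{trap} for $g$ is a finite, possibly empty, disjoint union $B\subset\Int X$ of smooth closed three-balls, such that $B=\{v\leq0\}$ for a smooth function $v$ that has $0$ as a regular value and is two-convex on $\{v\geq0\}$.
\end{definition}

A trap for $g$ has mean-convex boundary, and is a trap for all metrics near $g$. It is also a trap for every metric that agrees with $g$ on $X\setminus B$. By Proposition \ref{prop_basic}(c), the interior of a trap contains all closed minimal surfaces.

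\begin{proposition}[small traps]\label{prop_traps}
Suppose that $g$ has positive scalar curvature and mean-convex boundary. Given any finite, possibly empty, collection of traps for $g$, there is a trap for $g$ that is contained in all of them.
\end{proposition}

\begin{proof}
If $K_T=\emptyset$ for some $T$, then the empty set is a trap. Otherwise, the limiting surfaces in Theorem \ref{thm_white} are two-sided and stable, so they are spheres by \cite{SY}. For large $T$ the domain $K_T$ is therefore bounded by mean-convex spheres. Each of them bounds a ball. By Proposition \ref{prop_comp} (comparison with the level set flow) the set $X\setminus K_T$ is connected, so it is disjoint from these balls. Hence, these balls are the components of $K_T$.

Let $v$ be the function from that proposition. Choose a smooth function $\rho$ with regular value $0$ and $K_T=\{\rho\leq0\}$, which is two-convex near $\partial K_T$. Then $\rho+Mv$, for large $M$, shows that $K_T$ is a trap.

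Finally, let $B$ be one of the given traps. The limiting surfaces lie in $\Int B$, and hence so does $\partial K_T$ for large $T$. The connected set $X\setminus B$ contains $\partial X$ and misses $\partial K_T$, so it misses $K_T$.
\end{proof}

\bigskip

\section{Removing horizons}

The aim of this section is the following theorem, where $D^k$ denotes the closed unit disk.

\begin{theorem}[removing horizons]\label{thm_remove}
Let $\{g_s\}_{s\in D^k}$ be a family of metrics on $X$ with positive scalar curvature and mean-convex boundary, such that $g_s\in\HH$ for $s\in\partial D^k$. Then there is a family of functions $\varphi_s$, with $\varphi_s=0$ for $s\in\partial D^k$, such that $e^{2\varphi_s}g_s\in\HH$ for all $s\in D^k$.
\end{theorem}

We first treat a single ball, for which no curvature assumption is needed.

\begin{lemma}[removing horizons from a ball]\label{lemma_ball}
Let $\{h_s\}_{s\in D^m}$ be a family of metrics with mean-convex boundary on a three-ball $B$, which are horizon-free for $s\in\partial D^m$. Then there is a family of functions $\varphi_s$, vanishing near $\partial B$ and for $s\in\partial D^m$, such that $e^{2\varphi_s}h_s$ is horizon-free for all $s$.
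\end{lemma}

\begin{proof}
If $m=0$, only the last paragraph of the proof is needed, with $\tilde h=h$ and any diffeomorphism $\Phi:D^3\to B$. So let $m\geq1$. Choose $0<r_0<r_1<r_2<1$ such that $h_s$ is horizon-free for $|s|\geq r_0$. For these $s$, let $u_s$ be a family of functions as in Corollary \ref{cor_hf} (horizon-free metrics). Fix $p\in\Int B$, and choose $\eps>0$ such that the sets $\{u_s\geq-3\eps\}$ contain neither $p$ nor a critical point of $u_s$. Set $\tau=-2\eps$. Then $B_s:=\{u_s\leq\tau\}$ is a ball.

We begin by creating negative curvature. Let $\chi$ be a smooth nondecreasing function with $\chi=0$ on $[-\eps,\infty)$ and $\chi'=M$ on $(-\infty,\tau]$. Let $a:D^m\to[0,1]$ be continuous, equal to $1$ for $r_1\leq|s|\leq r_2$, and equal to $0$ for $|s|\leq r_0$ and for $|s|=1$. Set
\begin{equation}
\tilde h_s=e^{2a(s)\chi(u_s)}h_s,
\end{equation}
which is to be read as $h_s$ for $|s|\leq r_0$. For $|s|\geq r_0$ the function $u_s$ is two-convex for $\tilde h_s$ by Proposition \ref{prop_basic}(d), so $\tilde h_s$ is horizon-free.

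Now let $r_1\leq|s|\leq r_2$. By \eqref{conf_sec} and \eqref{conf_A}, if $M$ is large, then $(B_s,\tilde h_s)$ has negative sectional curvature and strictly convex boundary. Since $B_s$ is simply connected, the Cartan-Hadamard theorem for convex domains applies, see e.g.\ \cite[Chapter 3]{PSU}. Thus $\exp_p$ maps a star-shaped domain diffeomorphically onto $B_s$. The function $q_s=|\exp_p^{-1}|^2$ is smooth and strictly convex on $B_s$, has $p$ as its only critical point, and has positive normal derivative on $\partial B_s$. Choose $\sigma\in(0,\eps)$ such that $\langle\nabla u_s,\nabla q_s\rangle>0$ on $\{\tau-\sigma\leq u_s\leq\tau\}$. Let $\zeta$ be a cutoff function that equals $1$ on $(-\infty,\tau-\sigma/2]$ and vanishes on $[\tau-\sigma/4,\infty)$, and set
\begin{equation}
f_s=\frac{\theta(u_s-\tau+\sigma)+\delta\,\zeta(u_s)q_s}{\theta(\sigma-\tau)}.
\end{equation}
On $\{u_s\leq\tau-\sigma/2\}$ this function is two-convex for $\tilde h_s$, and $p$ is its only critical point. On $\{u_s\geq\tau-\sigma/2\}$ the first summand is two-convex without critical points, and hence so is $f_s$ if $\delta>0$ is small. Moreover, $f_s=1$ on $\partial B$, and $f_s$ is a constant multiple of $q_s$ near $p$.

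Next, we extend $f_s$ to the remaining parameters. Fix a diffeomorphism $\Phi_\ast:D^3\to B$ with $\Phi_\ast(0)=p$. Identify $T_pB$ with $\R^3$ by applying the Gram-Schmidt process for $\tilde h_s$ to the basis $d\Phi_\ast(e_i)$. For a unit vector $\omega$, let $\Phi_s(r\omega)$ be the point with $f_s=r^2$ on the gradient line of $f_s$ that leaves $p$ in direction $\omega$. Near the origin $\Phi_s$ is a rescaled exponential map. So $\Phi_s:D^3\to B$ is a family of diffeomorphisms with $f_s=|\Phi_s^{-1}|^2$. By Hatcher's theorem \cite{Hat} the inclusion $\mathrm{O}(3)\to\Diff(D^3)$ is a weak equivalence. Hence, so is the map $\Diff(D^3,0)\to\mathrm{GL}(3)$ given by the derivative at the origin. The derivatives of $\Phi_\ast^{-1}\Phi_s$ at the origin lie in the contractible group of upper triangular matrices with positive diagonal. Therefore the family $\Phi_s$ extends to all $|s|\leq r_2$, and we set $f_s=|\Phi_s^{-1}|^2$ for these $s$.

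Finally, choose $\eps'>0$ such that for all $|s|\leq r_1$, with respect to $\tilde h_s$, the function $f_s$ is two-convex on $\{f_s\leq\eps'\}$ and has mean-convex level sets on $\{f_s\geq1-2\eps'\}$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $[1-\eps',1]$ and $\psi'=M'$ on $[0,1-2\eps']$. Let $a':D^m\to[0,1]$ be continuous, equal to $1$ for $|s|\leq r_1$, and equal to $0$ for $|s|\geq r_2$. Consider the metrics $e^{2a'(s)\psi(f_s)}\tilde h_s$. For $|s|\geq r_2$ they equal $\tilde h_s$. For $r_1\leq|s|\leq r_2$ the function $f_s$ remains two-convex. For $|s|\leq r_1$ it remains two-convex on $\{f_s\leq\eps'\}$, and by \eqref{conf_A} all its regular level sets become mean-convex if $M'$ is large. Hence $e^{p'f_s}$ is two-convex for large $p'$. So all these metrics are horizon-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_remove}]
We first choose nested traps.

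\begin{claim}[nested traps]
There are a triangulation of $D^k$ and, for each closed simplex $\sigma$, a set $B_\sigma$ that is a trap for $g_s$ for all $s\in\sigma$, such that $B_\tau\subseteq B_\sigma$ whenever $\tau$ is a face of $\sigma$.
\end{claim}

\begin{proof}
For $i=k,k-1,\ldots,0$ we construct a finite collection $\mathcal{A}_i$ of compact sets whose relative interiors cover $D^k$. Each $A\in\mathcal{A}_i$ comes with a set $B_A$ that is a trap for all $g_s$, $s\in A$. We require that $B_A\subseteq B_{A'}$ whenever $A$ meets a member $A'$ of a collection with larger index.

Given $s$, Proposition \ref{prop_traps} (small traps) provides a trap for $g_s$ that is contained in $B_{A'}$ for all previously constructed $A'\ni s$. It remains a trap on a compact neighborhood of $s$, which we take so small that it meets only those previously constructed $A'$ that contain $s$. Finitely many such neighborhoods form $\mathcal{A}_i$.

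Now triangulate so finely that every simplex lies in a member of each collection. For an $i$-simplex $\sigma$, choose $A\in\mathcal{A}_i$ containing $\sigma$, and set $B_\sigma=B_A$.
\end{proof}

We construct $\varphi_s$ by induction over the skeleta, such that $\varphi_s=0$ on $X\setminus B_\sigma$ for $s\in\sigma$. On simplices in $\partial D^k$ we take $\varphi_s=0$. For any other simplex $\sigma$, the functions $\varphi_s$ are already defined for $s\in\partial\sigma$, and vanish on $X\setminus B_\sigma$. Extend them over $\sigma$ by coning off to zero. Then $B_\sigma$ is a trap for $e^{2\varphi_s}g_s$ for all $s\in\sigma$, and contains no closed minimal surface if $s\in\partial\sigma$. Apply Lemma \ref{lemma_ball} (removing horizons from a ball) to each component of $B_\sigma$, and add the resulting functions to $\varphi_s$. For the new metrics $B_\sigma$ is still a trap, and contains no closed minimal surface. Hence, they are horizon-free.
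\end{proof}

\bigskip

\section{Shrinking onto the spine}

In this section, we shrink $X$ through mean-convex domains towards a graph, without changing its topology. To this end, we use barriers that increase along a gradient flow.

\begin{definition}[spine]
Given a metric $g$ with mean-convex boundary, we call a smooth function $u$ \emph{admissible} if it is two-convex, satisfies $\partial_\nu u>0$ on $\partial X$, and has finitely many critical points. Its \emph{spine} $\Lambda$ is the set of points whose forward orbit under $Z=\nabla u$ never meets $\partial X$.
\end{definition}

The spine only depends on $u$ and the conformal class of $g$. Since orbits meet $\partial X$ transversally, for any compact family $(g_s,u_s)$ the set $\{(s,x):x\in\Lambda_s\}$ is compact.

\begin{lemma}[admissible families]\label{lemma_adm}
Every family $\{g_s\}_{s\in D^k}$ in $\HH$ has a family of admissible functions $u_s$.
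\end{lemma}

\begin{proof}
By Corollary \ref{cor_hf} (horizon-free metrics) and a smooth partition of unity, there are two-convex functions $u_s$ with $\partial_\nu u_s>0$ that depend smoothly on $s$. At critical points their Hessians have corank at most one. The jets of critical points of corank at most one that are not of type $A_m$ for any $m\leq k+1$ have codimension $k+4>\dim(D^k\times X)$, see \cite{AGV}. By Thom's transversality theorem, they do not occur after a small perturbation of the family. Critical points of type $A_m$ are isolated.
\end{proof}

\begin{lemma}[structure of the spine]\label{lemma_spine}
The spine consists of the critical points and finitely many orbits, each of which converges to critical points at both ends. If $x_0\in\Lambda$ is not a nondegenerate local minimum of $u$, then there is an embedded $C^4$-curve $\gamma$ through $x_0$, tangent to $Z$, such that near $x_0$ we have
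\begin{equation}\label{eq_spine}
\Lambda\cap\{u\leq u(x_0)\}=\gamma\cap\{u\leq u(x_0)\}.
\end{equation}
If $x_0$ is a critical point, then $\nabla^2u(x_0)$ is positive definite on the normal plane of $\gamma$.
\end{lemma}

\begin{proof}
Every orbit in $\Lambda$ exists for all times and converges to critical points at both ends. Let $q$ be a critical point, with Hessian eigenvalues $\mu_1\leq\mu_2\leq\mu_3$. By two-convexity $\mu_2>0$. If $\mu_1>0$, then no nonconstant orbit converges forwards to $q$. If $\mu_1\leq0$, we use the center-stable manifold theorem \cite{Shu}. It gives a locally invariant $C^4$-curve $\gamma$ through $q$, tangent to the first eigenline, that contains all points whose forward orbit stays near $q$. So at most two nonconstant orbits converge forwards to $q$. This proves the first assertion.

If $x_0$ is a regular point, we let $\gamma$ be its orbit. If $x_0=q$, we take the curve above. Orbits in $\Lambda$ that come arbitrarily close to $q$ either converge forwards to $q$, and then lie in $\gamma$ near $q$, or converge backwards to $q$, and then satisfy $u>u(q)$. Conversely, on each branch of $\gamma\setminus\{q\}$ either $Z$ points towards $q$, and the branch lies in $\Lambda$, or $u>u(q)$. This gives \eqref{eq_spine}.
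\end{proof}

\begin{proposition}[the core lies in the spine]\label{prop_corespine}
Let $u$ be admissible, and let $C$ be the core for $B=\emptyset$ and $Z=\nabla u$. Then $C\subseteq\Lambda$.
\end{proposition}

\begin{proof}
Suppose that $Y=C\setminus\Lambda$ is nonempty, and let $c=\max_{\bar Y}u$. Near any point outside $\Lambda$ the sets $C$ and $Y$ agree, and $u$ is good. Hence, by Lemma \ref{lemma_core} (cores), the maximum is attained only in $\Lambda\cap\{u=c\}$, which is a finite set. Let $x_0$ be a maximum point. It is a limit of points of $Y\subseteq\{u\leq c\}$, so it is not a nondegenerate local minimum of $u$. Let $\gamma$ be the curve from Lemma \ref{lemma_spine} (structure of the spine). Fix a small open ball $U$ around $x_0$ such that \eqref{eq_spine} holds in $\bar U$, and $\bar U\setminus\{x_0\}$ contains no critical point and no other maximum point. Then for some $\eta>0$ we have
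\begin{equation}\label{eq_gap}
u\leq c-\eta\quad\text{on }\bar Y\cap\partial U.
\end{equation}
Choose $y\in Y\cap U$ with $u(y)>c-\eta$. By \eqref{eq_spine} we have $y\notin\gamma$.

Let $r=\dist(\cdot,\gamma)$. On $\bar U\setminus\gamma$ consider an orthonormal frame $e_z,e_r,e_\vartheta$, where $e_r=\nabla r$, and $e_z$ is obtained from the tangent of $\gamma$ by parallel transport along the normal geodesics. Since $\nabla u$ is tangent to $\gamma$, there are constants $c_0>0$ and $L\geq1$ such that
\begin{equation}\label{eq_tube}
\begin{gathered}
\Delta_2u\geq c_0,\qquad |du|\leq L,\qquad |du(e_r)|+|du(e_\vartheta)|\leq Lr,\\
\big|\tr_P\big(\nabla^2r-r^{-1}e_\vartheta\otimes e_\vartheta\big)\big|\leq L\quad\text{for all planes }P.
\end{gathered}
\end{equation}
These constants can be fixed before $U$ is, so we can assume that $Lr\leq1$ on $U$. We can also assume that $du(e_r)\geq0$ on $U$ if $x_0$ is a critical point, and that $|\nabla u|$ is bounded away from zero on $U$ otherwise.

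Let $r_0\in(0,r(y))$ be small. For $r_1\ll r_0$ there is a smooth function $\mu:(0,\infty)\to[0,3L]$ with $\mu=3L$ on $(0,r_1]$, $\mu=0$ on $[r_0,\infty)$, and $|t\mu'(t)|\leq c_0/4$. For small $\delta>0$, consider
\begin{equation}
f=u+\psi(r),\qquad \psi(r)=\delta\log r-\int_r^\infty t\mu(t)\,dt .
\end{equation}

\begin{claim}[logarithmic barrier]
If first $r_0$ and then $\delta$ are chosen small enough, then on $U\setminus\gamma$ we have $Zf>0$, and the level sets of $f$ are mean-convex.
\end{claim}

\begin{proof}
We have $\psi'=\delta/r+r\mu>0$ and $Zf=|\nabla u|^2+\psi'\,du(e_r)$. If $x_0$ is critical, this is positive. If $x_0$ is regular, it is also positive, since $|\psi'\,du(e_r)|\leq L(\delta+3Lr_0^2)$.

Let $n=\nabla f/|\nabla f|$, with components $n_z,n_r,n_\vartheta$, and let $P=n^\perp$. Using $\nabla^2\psi(r)=\psi''e_r\otimes e_r+\psi'\nabla^2r$ and \eqref{eq_tube}, we obtain
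\begin{align*}
\tr_P\nabla^2f&\geq c_0+\frac{\delta}{r^2}(n_r^2-n_\vartheta^2)+\mu(2-n_r^2-n_\vartheta^2)+r\mu'(1-n_r^2)-L\Big(\frac{\delta}{r}+r\mu\Big)\\
&\geq\frac34c_0+\frac{\delta}{r^2}(n_r^2-n_\vartheta^2)-\frac{L\delta}{r}.
\end{align*}
For $r\geq r_1$ this is positive if $\delta$ is small. For $r<r_1$ we have $\mu=3L$, and hence
\begin{equation}
df(e_r)\geq\frac{\delta}{r}+2Lr\geq2|df(e_\vartheta)|.
\end{equation}
Thus $n_r^2-n_\vartheta^2\geq\frac34n_r^2$. If $L\delta/r\leq c_0/4$, we are done. Otherwise $df(e_r)\geq c_0/(4L)$, while $|df(e_z)|\leq L$. So $n_r^2\geq c_1$, where $c_1>0$ depends only on $c_0$ and $L$. Choosing $r_0<3c_1/(4L)$, we get $\frac{\delta}{r^2}\cdot\frac34c_1>\frac{L\delta}{r}$. This proves the claim.
\end{proof}

Decreasing $\delta$, we can assume that $f(y)=u(y)+\delta\log r(y)>c-\eta$. Note that $f\leq u$, and that $f\to-\infty$ at $\gamma$. So by \eqref{eq_gap} the maximum of $f$ over $\bar Y\cap\bar U\setminus\gamma$ is attained at a point $x\in U\setminus\gamma$. By \eqref{eq_spine} we have $x\notin\Lambda$, and thus $C=Y$ near $x$. For large $p$ the function $e^{pf}$ is good at $x$, and its restriction to $C$ has a local maximum there. This contradicts Lemma \ref{lemma_core} (cores).
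\end{proof}

\begin{theorem}[shrinking in families]\label{thm_shrink}
Let $(g_s,u_s)_{s\in D^k}$ be a family of metrics with mean-convex boundary and admissible functions. Let $\UU\subseteq D^k\times X$ be an open set that contains $\{s\}\times\Lambda_s$ for all $s$. Then there is a family of embeddings $j_{s,t}:X\to X$, $t\in[0,T]$, such that $j_{s,0}=\mathrm{id}$, each domain $j_{s,t}(X)$ is mean-convex for $g_s$, and $\{s\}\times j_{s,T}(X)\subset\UU$.
\end{theorem}

\begin{proof}
Set $Z_s=\nabla^{g_s}u_s$, and fix $s_0$. By Lemma \ref{lemma_core} (cores) and Proposition \ref{prop_corespine} (the core lies in the spine), there is a barrier $v$ for $(g_{s_0},Z_{s_0})$ with zero set contained in $\Lambda_{s_0}$. Choose $\eps>0$ with $\{s_0\}\times\{v\leq\eps\}\subset\UU$. Then, for all $s$ near $s_0$, the function $\theta(v-\eps)$ is a barrier for $(g_s,Z_s)$ whose zero set lies in the slice of $\UU$ over $s$. A partition of unity on $D^k$ yields a family of barriers $v_s$ for $(g_s,Z_s)$ with $\{s\}\times\{v_s=0\}\subset\UU$.

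Take $b$ from Proposition \ref{prop_basic}(e). Then $F_{s,t}=b+tv_s$ is a barrier for all $t\geq0$. Let $\beta$ be a smooth function that vanishes near $0$ and satisfies $\beta\geq0$ and $\beta(1)=1$. Consider the time-dependent vector field
\begin{equation}
W_{s,t}=-\frac{\beta(F_{s,t})\,v_s}{Z_sF_{s,t}}\,Z_s .
\end{equation}
It is smooth and points weakly inwards along $\partial X$. So its forward flow $j_{s,t}:X\to X$ exists and consists of embeddings. Along flow lines we have $\frac{d}{dt}F=v_s(1-\beta(F))$. Hence, $j_{s,t}$ maps $\partial X$ into $\{F_{s,t}=1\}$ and $\Int X$ into $\{F_{s,t}<1\}$. Since $F_{s,t}$ is good on $\{F_{s,t}=1\}$, the domain $j_{s,t}(X)$ is mean-convex. Finally, $j_{s,T}(X)\subseteq\{v_s\leq1/T\}$, and $v_s(x)$ has a positive lower bound on the compact complement of $\UU$. So any large $T$ works.
\end{proof}

\bigskip

\section{Creating curvature and the contractibility theorem}

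In this last section, we restore the curvature condition and prove the results stated in the introduction.

\begin{lemma}[curvature along the spine]\label{lemma_curv}
Let $u$ be admissible for $g$. For every $\eps>0$ there is a smooth function $\varphi$ with $\|\varphi\|_{C^1}<\eps$, such that for all two-planes $P$ at points of $\Lambda$ we have
\begin{equation}
\sec(P)-\tr_P\nabla^2\varphi-|d\varphi|^2>0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a cutoff function $\zeta$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and let $M=\max|\sec|+2$. Set
\begin{equation}
\varphi_1=-M\sum_q\zeta(d_q/a)\,d_q^2,
\end{equation}
where $q$ ranges over the critical points and $d_q=\dist(\cdot,q)$. For small $a$ this function is as small as we like in $C^1$, and $-\tr_P\nabla^2\varphi_1\geq M$ on the balls $\{d_q\leq a\}$.

By Lemma \ref{lemma_spine} (structure of the spine), away from the critical points $\Lambda$ is a smooth embedded curve. Choose a smooth function $\beta\geq0$ that vanishes near the critical points and equals $1$ outside the balls $\{d_q\leq a\}$. With $r=\dist(\cdot,\Lambda)$, set
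\begin{equation}
\varphi_2=-M'\beta\,\zeta(r/a')\,r^2 .
\end{equation}
Along $\Lambda$ we have $-\nabla^2\varphi_2=2M'\beta\,\Pi$, where $\Pi$ is the projection to the normal plane, and $\tr_P\Pi\geq1$ for all $P$. Choose $M'$ so large that $-\tr_P\nabla^2(\varphi_1+\varphi_2)\geq M$ along $\Lambda$. Then choose $a'$ so small that $\varphi_2$ is smooth and small in $C^1$. The function $\varphi=\varphi_1+\varphi_2$ has the desired properties.
\end{proof}

\begin{theorem}[creating curvature]\label{thm_create}
For $j=1,2,3$ the inclusion $\HH_j^>\to\HH$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Let $\{g_s\}_{s\in D^k}$, $k\geq0$, be a family in $\HH$ with $g_s\in\HH_j^>$ for $s\in\partial D^k$. We have to deform it, through families of the same kind, into $\HH_j^>$. Choose $u_s$ by Lemma \ref{lemma_adm} (admissible families), and fix a background metric to measure $C^1$-norms. By \eqref{conf_hess} and \eqref{conf_A} there is an $\eps>0$ such that, whenever $\|\varphi\|_{C^1}<\eps$, the metric $e^{2\varphi}g_s$ has mean-convex boundary and $u_s$ is admissible for it. Consider the condition
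\begin{equation}\label{eq_cond}
\|\varphi\|_{C^1}<\eps\quad\text{and}\quad\kappa_j\big(P\mapsto\sec(P)-\tr_P\nabla^2\varphi-|d\varphi|^2\big)>0\ \text{ on }\Lambda_s,
\end{equation}
where the second inequality is computed with $g_s$. This condition is convex in $\varphi$ and open in $s$. By Lemma \ref{lemma_curv} (curvature along the spine) it has a solution for every $s$, and near $\partial D^k$ it is solved by $\varphi=0$. A partition of unity gives a family of solutions $\varphi_s$ with $\varphi_s=0$ for $s\in\partial D^k$.

We first deform $g_s$ through the horizon-free metrics $e^{2t\varphi_s}g_s$ to $\tilde g_s=e^{2\varphi_s}g_s$. This changes neither the spines nor the metrics over $\partial D^k$. By \eqref{conf_sec} and \eqref{eq_cond}, the open set $\UU\subseteq D^k\times X$ on which $\tilde g_s$ satisfies $\kappa_j(\sec)>0$ contains all the spines. We then apply Theorem \ref{thm_shrink} (shrinking in families) to $(\tilde g_s,u_s)$, and continue the deformation with $j_{s,t}^\ast\tilde g_s$. These metrics have mean-convex boundary, and are horizon-free since $\tilde g_s$ is. They lie in $\HH_j^>$ if $s\in\partial D^k$ or $t=T$.
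\end{proof}

We recall the theorem of Carlotto-Li \cite{CL}: on a compact connected orientable three-manifold with boundary, the space of metrics with positive scalar curvature and mean-convex boundary is empty or contractible.

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_general}]
By Corollary \ref{cor_hf} (horizon-free metrics), it suffices to prove Theorem \ref{thm_general} for a handlebody $X$, and in this case $\HH\neq\emptyset$.

Consider any map $S^{k-1}\to\HH$, where $k\geq1$. By Theorem \ref{thm_create} (creating curvature) it is homotopic to a map into $\HH_3^>$. By the theorem of Carlotto-Li, the latter extends to a family over $D^k$ of metrics with positive scalar curvature and mean-convex boundary. Theorem \ref{thm_remove} (removing horizons) turns this extension into one with values in $\HH$. Hence $\HH$ is weakly contractible, and by Theorem \ref{thm_create} so are the spaces $\HH_j^>$. All these spaces are open subsets of a Fr\'echet space, so they are contractible by \cite{Pal}.

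It remains to treat $\HH_j^\geq$. For $g\in\HH$ consider the functions $w$ with
\begin{equation}
\Delta_2w>2|dw|^2\ \text{ on }X,\qquad 2\partial_\nu w<H\ \text{ on }\partial X .
\end{equation}
Small positive multiples of a two-convex function satisfy these conditions, and the conditions are convex in $w$ and open in $g$. Since $\HH$ is metrizable, we can choose a solution $w_g$ that depends continuously on $g$. Set $g_t=e^{-2tw_g}g$ for $t\in[0,1]$. By \eqref{conf_A} and \eqref{conf_hess}, the metric $g_t$ has mean-convex boundary and $w_g$ is two-convex for it, so $g_t\in\HH$. By \eqref{conf_sec}, if $g\in\HH_j^\geq$, then $g_t\in\HH_j^>$ for $t>0$. Hence $g\mapsto g_1$ is a homotopy inverse of the inclusion $\HH_j^>\to\HH_j^\geq$, and $\HH_j^\geq$ is contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_minimal}]
Consider a compact family of metrics with $\Ric>0$ and $H\geq0$, and for each of them let $d$ be the distance to $\partial X$. Let $\zeta$ be a cutoff function with values in $[0,1]$ that equals $1$ near $0$, and is supported in an interval where all the functions $d$ are smooth.

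The mean curvature of $\{d=t\}$ has $t$-derivative $|A|^2+\Ric(\nu,\nu)>0$. So pulling back by the flow of $\zeta(d)\nabla d$ for a short time moves the family instantly into the space with $\Ric>0$ and $H>0$. By Theorem \ref{thm_main}, the space with $\Ric>0$ and $H\geq0$ is therefore weakly contractible.

Next, extend $h=H/2\geq0$ constantly along the normal geodesics. For $t\in[0,1]$ and small $\delta>0$, set
\begin{equation}
\varphi=t\,h\,\zeta(d)\,\delta\,(1-e^{-d/\delta}),\qquad E=\zeta(d)e^{-d/\delta}.
\end{equation}
Since $h\geq0$ on the closed surface $\partial X$, we have $|\nabla h|\leq C\sqrt h$, where $C$ denotes constants independent of $\delta$ and of the member of the family. Hence
\begin{equation}
\Big|\nabla^2\varphi+\frac{thE}{\delta}\,\nabla d\otimes\nabla d\Big|+|d\varphi|^2\leq Ct\big(\sqrt h\,E+\delta\big).
\end{equation}
The Ricci tensor of $e^{2\varphi}g$ therefore satisfies
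\begin{align*}
\widetilde{\Ric}&=\Ric-\nabla^2\varphi+d\varphi\otimes d\varphi-(\Delta\varphi+|d\varphi|^2)g\\
&\geq\Ric+t\Big(\frac{hE}{\delta}-C\sqrt h\,E-C\delta\Big)g\geq\Ric-C\delta g,
\end{align*}
which is positive for small $\delta$. By \eqref{conf_A} the new mean curvature equals $(1-t)H$. So we have deformed the family into the space with $\Ric>0$ and $H=0$, while fixing the members that were already in it. Hence, the inclusion of this space into the space with $\Ric>0$ and $H\geq0$ is a weak equivalence.
\end{proof}

\bigskip

\end{document}
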